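\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\Chat}{\hat{\mathbb C}}
\newcommand{\CR}{\operatorname{CR}}
\newcommand{\ii}{\mathfrak i}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Minimal models and Liouville theory from loops]{Minimal models and Liouville theory with $c\le1$ from conformal loop ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}

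\begin{document}

\begin{abstract}
We express correlation functions of the Virasoro minimal models with $0<c<1$, at any number of points, as expectations for the simple conformal loop ensemble decorated by heights. We deduce that for every $0<c\le1$, the four-point function of imaginary (timelike) Liouville theory is the expectation of an explicit nonnegative observable of the ensemble. The proof rests on a Markov property of correlation functions with Cardy boundary conditions.

\bigskip

\noindent\textsc{R\'esum\'e.} Nous exprimons des fonctions de corr\'elation des mod\`eles minimaux, ainsi que la fonction \`a quatre points de la th\'eorie de Liouville imaginaire, comme des esp\'erances pour l'ensemble conforme de lacets simples.
\end{abstract}

\maketitle

\section{Introduction}

Kontsevich and Suhov \cite{KS} proposed to realize conformal field theories (CFT) of central charge $c\le 1$ by conformally covariant measures on simple loops. These measures are now known to be the SLE$_\kappa$ loop measures \cite{Zh,BJ}. Gordina, Qian and Wang \cite{GQW}, and independently Baverez and Jego \cite{BJ}, showed that they carry a representation of the Virasoro algebra, which is unitary for an indefinite form. This provides the symmetry algebra, but does not say which theories can be built from the loops.

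There are two basic families of spinless theories with $c\le1$. The \emph{minimal models} \cite{BPZ} have finitely many primary fields and include the unitary series. \emph{Liouville theory with $c\le1$}, also called imaginary or timelike, has a continuous spectrum. Its four-point function was defined by Ribault and Santachiara \cite{RS} as a contour integral of conformal blocks. Its three-point function has a meaning in terms of loops \cite{IJS,ACSW1}, and it is natural to ask whether the four-point function has one too.

In this work we obtain both families from the nested conformal loop ensemble CLE$_\kappa$, $8/3<\kappa\le4$, whose intensity is the SLE$_\kappa$ loop measure \cite{KW,ACSW2}. We use the parameters
\begin{gather*}
\beta=\frac2{\sqrt\kappa},\qquad P_0=\frac{\beta-\beta^{-1}}2,\qquad c=1-24P_0^2\in(0,1],\qquad \Delta(P)=P^2-P_0^2,\\
\theta=2\pi\beta P_0\in[0,\pi/2),\qquad n=2\cos\theta,\qquad \Delta_*=\Delta\big(1/(4\beta)\big)>0,
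\end{gather*}
and write $\Delta_j=\Delta(P_j)$. The observables are as follows.

\begin{itemize}
\item Given marked points $z_1,\dots,z_M$, let $\eta_j$ be the outermost loop that surrounds $z_j$ and no other marked point. On the sphere, this is the loop farthest from $z_j$ among those separating $z_j$ from all the other marked points. Let $\CR(\eta_j,z_j)$ be the conformal radius, seen from $z_j$, of the side of $\eta_j$ containing $z_j$. At $\infty$ we use the coordinate $1/z$.
\item Suppose $\kappa=4p/p'$ with coprime integers $p<p'<3p/2$, and put $[a]=\sin(a\theta)/\sin\theta$. Each loop $\ell$ receives a \emph{height} $h(\ell)\in\{1,\dots,p-1\}$. On entering a loop, the height moves from $a$ to $b=a\pm1$ with weight
\[
w(a,b)=\frac{[b]}{n[a]}.
\]
These weights sum to $1$. They are probabilities in the unitary case $p'=p+1$. In general, expectation over the heights of finitely many loops means the corresponding finite weighted sum.
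\item For four points on the sphere, let $N$ be the number of loops that separate two of them from the other two. We set $\binom N{N/2}=0$ if $N$ is odd.
\end{itemize}

Our first main result concerns the diagonal minimal model with parameters $(p,p')$. Its primary fields $\phi_P$ and boundary conditions are recalled in Section~\ref{s:mm}. Put
\[
f_P(a)=\frac{\sin(2\pi\beta Pa)}{[a]\sin(2\pi\beta P)}.
\]

\begin{thm}[See Section~\ref{s:dom}]\label{t:mm}
Let $D\subsetneq\C$ be simply connected and $1\le a<p$. For any primary fields with $\Delta_j<\Delta_*$ and any distinct $z_1,\dots,z_M\in D$,
\[
\Big\la\prod_{j=1}^M\phi_{P_j}(z_j)\Big\ra_{D,a}=\E\Big[\prod_{j=1}^M\CR(\eta_j,z_j)^{-2\Delta_j}f_{P_j}\big(h(\eta_j)\big)\Big].
\]
The left side has the Cardy boundary condition $(a,1)$. The right side refers to nested CLE$_\kappa$ in $D$ with height $a$ on $\partial D$.
\end{thm}

In the unitary series the theorem covers the Kac fields $(k,k)$ with $k<p/2$. For every $p\ge5$ this includes the order parameter $(2,2)$, which generates all primary fields under operator products. Thus these unitary theories are determined by a probability measure on loops and heights.

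Our second main result concerns the Liouville four-point function
\begin{equation}\label{e:Z}
\mathcal Z(z)=\int_{\R+\ii\eps}\Phi(P)\,\dd P,\quad
\Phi(P)=\frac{C(P_1,P_2,P)\,C(P,P_3,P_4)}{C(P,P,P_0)}\,\mathcal F_P(z)\mathcal F_P(\bar z).
\end{equation}
Here $\eps>0$, $C$ is the imaginary DOZZ constant and $\mathcal F_P$ is the Virasoro conformal block. They are recalled in Section~\ref{s:const}, together with the explicit factor $\cN$ that normalizes the fields in the three-point formula of \cite{ACSW1}.

\begin{thm}[See Section~\ref{s:liou}]\label{t:L}
Let $\kappa\in(8/3,4]$, $z\in\C\setminus\{0,1\}$ and $\Re\Delta_j<\Delta_*$. For nested CLE$_\kappa$ on $\Chat$ with $(z_1,z_2,z_3,z_4)=(0,z,1,\infty)$,
\[
\E\Big[n^{-N}\binom N{N/2}\prod_{j=1}^4\CR(\eta_j,z_j)^{-2\Delta_j}\Big]=\beta\prod_{j=1}^4\cN(P_j)\;\mathcal Z(z).
\]
\end{thm}

In particular, $\mathcal Z$ is positive for real $\Delta_j<\Delta_*$, although the theory is not unitary. Its crossing symmetry becomes the M\"obius invariance of CLE. The binomial coefficient counts the orientations of the $N$ loops with zero total height change.

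Both theorems come from the following Markov property.

\begin{prop}[See Section~\ref{s:mart}]\label{p:markov}
In the setting of Theorem~\ref{t:mm},
\[
\Big\la\prod_j\phi_{P_j}(z_j)\Big\ra_{D,a}=\E\Big[\prod_\ell\ \sum_b w(a,b)\Big\la\prod_{z_j\in D_\ell}\phi_{P_j}(z_j)\Big\ra_{D_\ell,b}\Big],
\]
where $\ell$ runs over the outermost loops and $D_\ell$ is the interior of $\ell$.
\end{prop}

To prove it, we explore the loops one at a time. The weights $w$ are exactly those for which the two boundary fields at the ends of a new loop fuse into the vacuum module. This makes the correlation function a martingale through the creation of infinitely many loops. To reach Liouville theory, we let the Kac labels grow, and the binomial coefficient appears by equidistribution.

Several ideas are borrowed. The heights are those of Pasquier's lattice models \cite{Pa}, whose relation to SLE was discussed by Cardy \cite{Ca}. That correlation functions give SLE local martingales goes back to Bauer and Bernard \cite{BB}. Dub\'edat \cite{Du} used such a martingale to identify CLE$_4$ observables with isomonodromic tau functions, and his work is the closest precedent for our method. See also the martingale approach to CLE of Miller and Werner \cite{MW}. Limits of minimal models and of degenerate fields were used to define theories with continuous spectrum in \cite{RW,RS,Ri}.

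On the side of loop models, the three-point formula was predicted in \cite{IJS} and proved by Ang, Cai, Sun and Wu \cite{ACSW1}. Conformal block formulas for further correlation functions appeared recently in \cite{JSW,CJSW,Full}. Path integral approaches to imaginary Liouville theory are developed in \cite{Ch,UGRS}, and its crossing symmetry was studied at $c=1$ in \cite{GS} and at rational $\beta^2$ in \cite{RT}.

We do not treat non-simple loops, or Liouville correlations at more than four points. For $(p,p')=(3,4)$ and $(4,5)$, the restriction $\Delta_j<\Delta_*$ leaves only the identity field.

\section{Preliminaries}

\subsection{Conformal loop ensembles}

The outermost loops of CLE$_\kappa$ in $D$ are the outer boundaries of the outermost clusters of a Brownian loop soup, whose intensity increases with $\kappa$ \cite{SW}. The nested ensemble is obtained by iterating inside each loop. We write $\ell_g(z)$ for the $g$-th loop around $z$, with $\ell_0(z)=\partial D$. By \cite{SSW}, for $D=\D$,
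\begin{equation}\label{e:ssw}
\E\big[\CR(\ell_1(0),0)^{-2\Delta(P)}\big]=\frac{\cos\theta}{\cos(2\pi\beta P)},\qquad \Delta(P)<\Delta_*.
\end{equation}

Nested CLE$_\kappa$ on $\Chat$ is M\"obius invariant \cite{KW}. If we discover the loops around $0$ starting from $\infty$ and stop at one of them, its interior contains a conditionally independent nested CLE. The logarithms of the conformal radii of these loops form a stationary renewal process.

\begin{lem}\label{l:est}
\begin{enumerate}
\item Let $0\le\lambda_j<2\Delta_*$, $d=\min_{i\ne j}|z_i-z_j|$ and $\rho_{j,g}=\min\{d,\CR(\ell_g(z_j),z_j)\}$. Then $\E\big[\prod_j\rho_{j,g}^{-\lambda_j}\big]\le C^g\prod_j\rho_{j,0}^{-\lambda_j}$ for a constant $C$.
\item The number of loops in $D$ surrounding two given points has all exponential moments, uniformly in $\kappa$. So does the number of loops in $\Chat$ separating two given points from two others.
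\end{enumerate}
\end{lem}

\begin{proof}
(1) The balls $B(z_j,\rho_{j,0}/4)$ are disjoint and lie in $D$. Restricting the loop soup to them gives independent ensembles. The outermost loop around $z_j$ in the $j$-th ball is enclosed by $\ell_1(z_j)$. So \eqref{e:ssw} gives the case $g=1$, and we iterate.

(2) Map $D$ onto $\D$ so that the points go to $0$ and $u>0$. Let $\varrho<1$ be the maximal modulus on $\ell_1(0)$. If $g$ loops surround both points, the Schwarz lemma gives $u\le\varrho_1\cdots\varrho_g$ for independent copies $\varrho_i$ of $\varrho$. This has probability at most $u^{-A}\E[\varrho^A]^g$. As $A\to\infty$, $\E[\varrho^A]\to0$, uniformly in $\kappa\le4$ by monotonicity. On the sphere, apply this inside the first separating loop. That domain omits two fixed points, so $u$ is bounded below by Koebe's theorem.
\end{proof}

\begin{lem}\label{l:cont}
For four marked points on $\Chat$, the joint law of the radii $\CR(\eta_j,z_j)$, of $N$, and of the partition of the points by the $N$ loops is left-continuous in $\kappa\in(8/3,4]$.
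\end{lem}

\begin{proof}
Say that Jordan curves converge to a Jordan curve $\ell$ if each compact set on either side of $\ell$ is eventually on the corresponding side of them. This implies convergence of conformal radii, and is preserved by conformal maps that converge near $\ell$.

Couple the loop soups in $\D$ monotonically and let $\kappa'\uparrow\kappa$. The interior of $\ell_1(z)$ increases to a simply connected subset of the corresponding interior for $\kappa$. By \eqref{e:ssw}, the conformal radii of these two sets have the same law, so the sets coincide. Hence the outermost loops converge. Iterating gives a coupling in which all the loops $\ell_g(z)$, with $z$ rational, converge.

On the sphere take $z_4=\infty$. Let $\ell$ be the first loop around $0$, coming from $\infty$, with $r:=\CR(\ell,0)\le R$. The law of $r/R$ does not depend on $R$, and is continuous in $\kappa$ by \eqref{e:ssw}. The ensemble inside $\ell$ is the image of a nested CLE in $r\D$ under a univalent map $F$ with $F(0)=0$ and $F'(0)=1$. By the distortion theorem, as $R\to\infty$, $F$ tends to the identity locally uniformly in probability, uniformly for $\kappa'$ near $\kappa$. For fixed $R$, couple the ensembles in the round disks as above. Letting $R\to\infty$ slowly enough as $\kappa'\uparrow\kappa$, we obtain couplings in which the finitely many loops that determine our variables converge in probability.
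\end{proof}

For $\kappa<4$, we use the exploration of CLE$_\kappa$ in $\HH$ by the totally asymmetric SLE$_\kappa(\kappa-6)$ process. It has the following properties \cite{Sh,SW,WW,MSW}.

\begin{itemize}
\item[(E1)] It is a continuous curve $\gamma$ with Loewner maps $g_t:H_t\to\HH$ and driving function $W$. There is a continuous adapted process $O$ such that $X=W-O$ is nonnegative, starts at $0$, and has an unbounded zero set of zero Lebesgue measure. While $X>0$,
\[
\dd W=\sqrt\kappa\,\dd B+(\kappa-6)X^{-1}\dd t,\qquad \dd O=-2X^{-1}\dd t.
\]
\item[(E2)] During each excursion of $X$, the curve traces an outermost loop, which meets $\R$ and the past of $\gamma$ only at its starting point. The arc $I_t=g_t^{-1}((O_t,W_t))$ is the inner side of the part traced so far. The curve never enters the interior of a loop.
\item[(E3)] Let $\tau=\inf\{t\ge1:X_t=0\}$. Given the exploration up to $\tau$, the components of $\HH\setminus\gamma[0,\tau]$ that are not interiors of traced loops contain independent CLEs.
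\end{itemize}

\subsection{Minimal models}\label{s:mm}

Put $P_{r,s}=(r\beta-s/\beta)/2$, so that $P_0=P_{1,1}$. Let $\beta^2=p'/p$. The modules of the simple Virasoro vertex algebra of central charge $c$ form a modular tensor category $\mathcal C$ \cite{Hu}. Its simple objects $V_P$ are self-dual, of highest weight $\Delta(P)$, where $P$ runs over
\[
\mathcal K=\{|P_{r,s}|:1\le r<p,\ 1\le s<p'\}.
\]
Write $A_a=V_{P_{a,1}}$. The highest weight of $A_a$ is strictly increasing in $a$. The product $A_a\otimes A_b$ is a multiplicity-free sum of modules $A_k$, starting with $k=|a-b|+1$. By the formula for the $S$-matrix, an $A_a$-loop around a $V_P$-strand acts by the scalar $[a]f_P(a)$. In particular $\dim A_a=[a]\ne0$ and $\dim A_2=n$.

We use two standard properties of genus zero conformal blocks \cite{BK,NT,Hu,Gu,DW}.

\begin{itemize}
\item[(B1)] Let $\Gamma$ be a $\mathcal C$-labelled ribbon graph in the ball bounded by $\Chat$, whose free ends have simple labels and lie at marked points with local coordinates. It determines a conformal block, whose value on the highest weight vectors we denote by $\la\Gamma\ra$. This assignment respects the linear relations of $\mathcal C$. Moving the points together with $\Gamma$ is analytic continuation. The function $\la\Gamma\ra$ is M\"obius covariant and satisfies the BPZ equations.
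\item[(B2)] Suppose the sphere is sewn from a tree of spheres with parameters $t_e$, and $\Gamma$ crosses a disk spanning each neck in one strand, with a simple label $V_e$ of highest weight $\Delta_e$. Then $\la\Gamma\ra$ is $\prod t_e^{\Delta_e}$ times a power series in the $t_e$. The series converges near $0$, locally uniformly in the moduli of the pieces. Its coefficient of $\prod t_e^{k_e}$ is obtained by inserting dual bases of level $k_e$ of $V_e$ into the blocks of the pieces.
\end{itemize}

Correlation functions with Cardy boundary conditions are defined as in \cite{FFFS}. Let $D=\HH$, and view the ball as hyperbolic space. Join $z_j$ to $\bar z_j$ by a geodesic strand labelled $V_{P_j}$, with reflection symmetric framing. In the disk spanning $\R\cup\{\infty\}$, draw a circle around all these strands.

For the boundary condition $a$, label the circle by $A_a$. Given a boundary arc $I=(y,x)$ and $b=a\pm1$, we can instead label it by $A_b$ along $I$ and by $A_a$ elsewhere, and join the two changes of label to $x$ and $y$ by $A_2$-strands. In either case, call the graph $\Gamma$, and let $\Gamma_\varnothing$ be the same graph without the geodesic strands. The ratio $\la\Gamma\ra/\la\Gamma_\varnothing\ra$ is denoted, respectively, by
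\[
\Big\la\prod_j\phi_{P_j}(z_j)\Big\ra_{D,a}\qquad\text{and}\qquad\Big\la\prod_j\phi_{P_j}(z_j)\Big\ra_{D,a,b,I}.
\]
The denominator is $[a]$ in the first case, and a nonzero multiple of $|x-y|^{-(6-\kappa)/\kappa}$ in the second. We pass to other domains by conformal covariance, and normalize the fields so that
\begin{equation}\label{e:one}
\la\phi_P(z)\ra_{D,a}=f_P(a)\CR(\partial D,z)^{-2\Delta(P)}.
\end{equation}
The field $\phi_{P_0}$ is the identity.

Decompose $\bigotimes_jV_{P_j}$ into simple objects and apply (B2). As $R=\CR(\partial D,0)\to\infty$ with the points fixed, we get
\begin{equation}\label{e:bulk}
\Big\la\prod_j\phi_{P_j}(z_j)\Big\ra_{D,a}=\sum_{P\in\mathcal K}f_P(a)R^{-2\Delta(P)}\big(c_P+o(1)\big),
\end{equation}
where the terms $c_P+o(1)$ do not depend on $a$. The coefficient $c_{P_0}$ is the correlation function $\la\prod_j\phi_{P_j}(z_j)\ra_{\Chat}$ of the diagonal minimal model on the sphere \cite{FFFS}.

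\subsection{Structure constants and conformal blocks}\label{s:const}

Let $Q=\beta+\beta^{-1}$, let $\Gamma_\beta$ be the double gamma function, and let $\Upsilon(x)=1/(\Gamma_\beta(x)\Gamma_\beta(Q-x))$. The function $\Upsilon$ is entire, and its zeros lie in $\R\setminus(0,Q)$. Define
\[
C(P_1,P_2,P_3)\propto\prod_{\pm,\pm}\Upsilon\big(\tfrac Q2+P_1\pm P_2\pm P_3\big),\quad
\cN(P)\propto\frac{\Gamma_\beta(\beta+2P)\Gamma_\beta(\beta-2P)}{\cos(2\pi\beta P)},
\]
with the constants fixed by $C(P_0,P_0,P_0)=\cN(P_0)=1$. Both are even in each variable. In this notation, the three-point formula of \cite{ACSW1} at $(0,1,\infty)$ reads
\begin{equation}\label{e:three}
\E\Big[\prod_{j=1}^3\CR(\eta_j,z_j)^{-2\Delta_j}\Big]=\prod_{j=1}^3\cN(P_j)\;C(P_1,P_2,P_3),\qquad \Delta_j<\Delta_*.
\end{equation}

The same function gives the structure constants of the minimal models \cite{DF,Z2,Ri}. There are constants $\nu_P\neq0$, with $\nu_{P_0}=1$, such that the three-point function at $(0,1,\infty)$ is $\nu_{P_1}\nu_{P_2}\nu_{P_3}C(P_1,P_2,P_3)$ whenever the fusion rules allow it. Consequently
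\begin{equation}\label{e:mm4}
\la\phi_{P_1}(0)\phi_{P_2}(z)\phi_{P_3}(1)\phi_{P_4}(\infty)\ra_{\Chat}=\prod_{j=1}^4\nu_{P_j}\sum_P\Phi(P).
\end{equation}
The sum is over the $V_P$ that occur in both $V_{P_1}\otimes V_{P_2}$ and $V_{P_3}\otimes V_{P_4}$, and here $\mathcal F_P$ is the block of the irreducible module.

For $P\notin\R$, $\mathcal F_P(z)=z^{\Delta(P)-\Delta_1-\Delta_2}(1+\cdots)$ is the block of the Verma module of highest weight $\Delta(P)$. In terms of the nome $q\in\D$, for which $z=\vartheta_2(q)^4/\vartheta_3(q)^4$, we write
\begin{equation}\label{e:H}
\mathcal F_P(z)=\frac{(16q)^{P^2}\,H(P^2,q)}{z^{P_0^2+\Delta_1+\Delta_2}\,(1-z)^{P_0^2+\Delta_2+\Delta_3}\,\vartheta_3(q)^{12P_0^2+4\sum\Delta_j}},
\end{equation}
where $H(x,q)=\sum_{m\ge0}H_m(x)q^m$. The factor $\mathcal F_P(\bar z)$ is evaluated at $\bar q$, with conjugate branches. Convergence is established in Lemma~\ref{l:block}.

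\section{Markov property of correlation functions}

The goal of this section is Proposition~\ref{p:markov}. Throughout, $\kappa=4p/p'$.

\subsection{Clustering}

Let $G$ be either of the two correlation functions of Section~\ref{s:mm}, multiplied by $\prod_j\CR(\partial D,z_j)^{2\Delta_j}$. It is conformally invariant.

\begin{lem}\label{l:cluster}
Fix $\delta>0$, and consider configurations in which the hyperbolic distances between the $z_j$ are at least $\delta$.
\begin{enumerate}
\item The function $G$ is bounded.
\item Consider a sequence of configurations in which the points split into groups, with bounded distances within each group and diverging distances between groups. Then $G-\prod_SG_S\to0$, where $G_S$ is the function for the group $S$ alone, with the same boundary condition.
\item If the harmonic measure of $I$ seen from $S$ tends to $0$ (resp., to $1$), then $G_S$ can be replaced by the function with constant boundary condition $a$ (resp., $b$).
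\end{enumerate}
\end{lem}

\begin{proof}
For a constant boundary condition, add two boundary points $x,y$ labelled by the vacuum. Any sequence of doubled configurations $(z_j,\bar z_j,x,y)$ has a subsequence converging to a stable curve. Because of the lower bound on distances, the limit is the double of a tree of disks joined at boundary nodes. Two points $z_j$ lie in the same disk exactly when their distance stays bounded. Along the subsequence, the configurations are obtained by sewing disks with converging moduli, with parameters $t_e\downarrow0$.

The disk spanning a neck meets no geodesic strand. It meets $\Gamma$ only in two points of the circle. Decompose the product of these two labels into simple objects. If the neck does not separate the two changes of label, the labels agree, and the summand of lowest weight is $A_1$. Otherwise they are $A_a$ and $A_b$, and the summand of lowest weight is $A_2$. In both cases this summand occurs once, and the others have strictly larger weight.

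Apply (B2) to $\Gamma$ and $\Gamma_\varnothing$ with these decompositions. The two leading terms have the same powers of the $t_e$ and the same constant factors. That of $\Gamma_\varnothing$ is nonzero, since each disk contributes either a dimension or a two-point function of $A_2$. The conformal radii, measured in the coordinates of the pieces, converge to those of the limiting disks. Hence $G$ converges to the product of the functions $G$ of these disks, with the induced boundary conditions. A disk without any $z_j$ contributes $1$.

Thus every sequence has a subsequence along which $G$ converges, which proves (1). The same argument, with the points outside $S$ labelled by the vacuum, shows that $G_S$ converges to the factor of the disk containing $S$. This proves (2). Under the assumption of (3), that disk has constant boundary condition $a$ (resp., $b$).
\end{proof}

\subsection{The exploration martingale}\label{s:mart}

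For $y<x$ and $\mathbf z=(z_j)$, define
\[
Y(x,y,\mathbf z)=\sum_bw(a,b)\Big\la\prod_j\phi_{P_j}(z_j)\Big\ra_{\HH,a,b,(y,x)},\qquad Y_0(\mathbf z)=\Big\la\prod_j\phi_{P_j}(z_j)\Big\ra_{\HH,a}.
\]
As $x-y\to0$, the individual terms of $Y$ may contain the power $(x-y)^{8/\kappa-1}$. The next lemma shows that it cancels.

\begin{lem}\label{l:vac}
We have $Y=Y_0+(x-y)^2Y_1$, where $Y_1$ is smooth up to $x=y$.
\end{lem}

\begin{proof}
Let $\Gamma^b$ be the graph with label $A_b$ along $I$. Let $\Theta_b\ne0$ be the value of the theta graph formed by its two vertices, and let $\alpha$ be an $A_2$-strand from $y$ to $x$ along $I$. Taking a trace shows that $\Gamma^b_\varnothing=(\Theta_b/n)\,\alpha$. The decomposition of the identity of $A_a\otimes A_2$ reads
\[
\sum_b\frac{[b]}{\Theta_b}\,\Gamma^b=\Gamma\sqcup\alpha,
\]
where $\Gamma$ is the graph with constant label $A_a$. Therefore
\[
Y=\sum_b\frac{[b]}{n[a]}\,\frac{n\la\Gamma^b\ra}{\Theta_b\la\alpha\ra}=\frac{\la\Gamma\sqcup\alpha\ra}{[a]\la\alpha\ra}.
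\]
No strand crosses a neck separating $x,y$ from the other points. By (B2) with the vacuum label, $Y$ is a convergent power series in $x-y$ with constant term $Y_0$. There is no linear term, since the vacuum module has no vector of level one.
\end{proof}

We set $Y(x,x,\mathbf z)=Y_0(\mathbf z)$.

\begin{lem}\label{l:loc}
The process $\prod_j|g_t'(z_j)|^{2\Delta_j}\,Y(W_t,O_t,g_t(\mathbf z))$ is a local martingale until the first time one of the $z_j$ is swallowed.
\end{lem}

\begin{proof}
The second order BPZ equation at $x$, after division by $\la\alpha\ra$, is $\mathcal AY=0$ for $y<x$, where
\[
\mathcal A=\frac\kappa2\partial_x^2+\frac{(\kappa-6)\partial_x-2\partial_y}{x-y}+\sum_j\sum_{u\in\{z_j,\bar z_j\}}\Big(\frac{2\,\partial_u}{u-x}-\frac{2\Delta_j}{(u-x)^2}\Big).
\]
So the drift vanishes during the excursions of $X$. To cross the zero set of $X$, where $W$ is not a semimartingale, take a smooth $\chi$ equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Put
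\[
Y^\eps=Y_0+\chi\big((x-y)/\eps\big)(x-y)^2Y_1.
\]
Stop the process so that $t$, $|W|$, $|O|$ and $1/\Im g_t(z_j)$ stay bounded. It\^o's formula applies to $Y^\eps$, because it does not depend on $(x,y)$ when $x-y\le\eps$.

We have $\mathcal AY^\eps=0$ for $x-y\ge2\eps$. Elsewhere $\mathcal AY^\eps$ is bounded uniformly in $\eps$: the first derivatives of $Y^\eps$ in $x,y$ are $O(x-y)$, and the second derivatives are $O(1)$. The total drift is thus at most a constant times the time spent by $X$ in $[0,2\eps]$. This tends to $0$ in $L^1$ by (E1). Since $Y^\eps\to Y$ uniformly, the stopped process is a martingale.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:markov}]
Take $D=\HH$. Let $Z_t$ be the product, over the components $U$ of $\HH\setminus\gamma[0,t]$, of the following correlation functions of the fields lying in $U$:
\begin{itemize}
\item $\sum_bw(a,b)\la\cdots\ra_{U,a,b,I_t}$ if $U=H_t$ and $X_t>0$;
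\item $\sum_bw(a,b)\la\cdots\ra_{U,b}$ if $U$ is the interior of a traced loop;
\item $\la\cdots\ra_{U,a}$ otherwise.
\end{itemize}
By Lemma~\ref{l:loc}, $Z$ is a local martingale between the finitely many times at which marked points are swallowed. We check that it is continuous at such a time $T$.

As $t\uparrow T$, for each point not yet swallowed, $(H_t,z_j)$ converges in the Carath\'eodory sense to the component of $z_j$ at time $T$. The hyperbolic distance between points in different components diverges. So Lemma~\ref{l:cluster} applies, and it remains to identify the boundary conditions.

If $T$ ends an excursion, the only new component is the interior of the loop, by (E2). The harmonic measure of $I_t$ tends to $1$ from the points inside, and to $0$ from the others. Otherwise $T$ is a limit from the left of zeros of $X$, because no point is swallowed during an excursion. The diameter of $I_t$ then tends to $0$ by continuity of $\gamma$, and so does its harmonic measure from each $z_j$. In both cases Lemma~\ref{l:cluster} gives $Z_{T-}=Z_T$.

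Hyperbolic distances increase as the domain shrinks, and the component of $z_j$ always contains the interior of $\ell_1(z_j)$. By Lemma~\ref{l:cluster}(1),
\begin{equation}\label{e:dom}
|Z_t|\le C\prod_j\CR(\ell_1(z_j),z_j)^{-\max(2\Delta_j,0)}.
\end{equation}
The right side is integrable by Lemma~\ref{l:est}(1). Hence $Z_0=\E[Z_\tau]$.

By (E3), we can repeat this step in any component that contains a marked point and is not the interior of a loop. Fix $z_*\in\HH$ that has positive probability of being enclosed by a loop before time $\tau$, and at each step map such a marked point to $z_*$. After an almost surely finite number of steps, every marked point is inside a traced loop. The bound \eqref{e:dom} holds throughout, so dominated convergence completes the proof.
\end{proof}

\section{Minimal models from loops}

\subsection{Simply connected domains}\label{s:dom}

\begin{proof}[Proof of Theorem~\ref{t:mm}]
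Apply Proposition~\ref{p:markov} in $D$, then in every outermost loop containing at least two marked points, and so on. After $g$ generations we obtain a random variable $Z^{(g)}$ whose expectation is the correlation function.

Let $K\ge1$ be the first generation at which the loops $\ell_g(z_j)$ are all distinct. For $g\ge K$, \eqref{e:one} shows that $Z^{(g)}$ is the product in the theorem, summed over heights. Put $\lambda_j=\max(2\Delta_j,0)$. Each generation involves at most $M$ loops and $w$ is bounded, so Lemma~\ref{l:cluster}(1) gives
\[
\sup_g|Z^{(g)}|\le\sum_{g\ge1}C^g\,\mathbf 1_{\{K\ge g\}}\prod_j\rho_{j,g}^{-\lambda_j}.
\]
By Lemma~\ref{l:est}(1), for some $s>1$ the $L^s$ norm of the product grows at most exponentially in $g$. By Lemma~\ref{l:est}(2), $\mathbb P(K\ge g)$ decays faster than any exponential. H\"older's inequality shows that the sum is integrable, and we let $g\to\infty$.
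\end{proof}

\subsection{The sphere}

The weights $w$ are reversible for the probability measure $\varpi(a)\propto[a]^2$. We can therefore give stationary heights to the tree of regions cut out by any finite set of loops in $\Chat$, without choosing a root. We write $h(\eta_j)$ for the height adjacent to $\eta_j$ on the side of $z_j$. Note that
\begin{equation}\label{e:eig}
\sum_bw(a,b)f_P(b)=\frac{\cos(2\pi\beta P)}{\cos\theta}f_P(a).
\end{equation}

\begin{cor}\label{c:sphere}
If $M\ge3$ and all $\Delta_j\le0$, then with stationary heights
\[
\Big\la\prod_j\phi_{P_j}(z_j)\Big\ra_{\Chat}=\E\Big[\prod_j\CR(\eta_j,z_j)^{-2\Delta_j}f_{P_j}\big(h(\eta_j)\big)\Big].
\]
\end{cor}

\begin{proof}
By M\"obius covariance we may take all $z_j$ finite. Average \eqref{e:bulk} against $\varpi$. By \eqref{e:eig}, only momenta with $\cos(2\pi\beta P)=\cos\theta$ survive. The smallest of these is $P_0$, so the average converges to the left side as $\CR(\partial D,0)\to\infty$.

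Let $\tilde\eta_j$ be the outermost loop whose bounded side contains $z_j$ and no other marked point. Let $\tilde Z$ be the product in the statement for these loops, summed over heights. The radii are bounded by Koebe's theorem. By stationarity, loops surrounding all the marked points do not affect the sum over heights. So $\tilde Z$ is integrable by Lemma~\ref{l:est}(2).

Condition on the first loop around $0$, coming from $\infty$, with conformal radius at most $R$. With probability tending to one as $R\to\infty$, this radius exceeds $\sqrt R$. Theorem~\ref{t:mm} inside this loop then shows that $\E[\tilde Z]$ equals the left side.

Finally, $\tilde\eta_j=\eta_j$ unless $\infty$ is on the same side of $\eta_j$ as $z_j$. In that case, apply Theorem~\ref{t:mm} in this side, with $\phi_{P_j}$ at $z_j$ and the identity at $\infty$. Together with \eqref{e:one}, it allows us to replace $\tilde\eta_j$ by $\eta_j$.
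\end{proof}

\section{Liouville theory from loops}

We now fix $(z_1,z_2,z_3,z_4)=(0,z,1,\infty)$ and write $\Pi=\prod_j\CR(\eta_j,z_j)^{-2\Delta_j}$. This variable is bounded when all $\Re\Delta_j\le0$. The $N$ separating loops are disjoint, so they all pair $z_2$ with the same point $z_J$, $J\in\{1,3,4\}$. We put $J=1$ if $N=0$.

\subsection{One degenerate field}

\begin{prop}\label{p:deg}
Let $\kappa$ be irrational. Let $P_2=P_{2u+1,2v+1}$ with integers $u,v\ge0$, and suppose $|P_2|<P_0$. If $P_1\notin\R$ and all $\Re\Delta_j<0$, then
\begin{multline}\label{e:deg}
\E\Big[\Pi\sum_{|k|\le u}\Big(\frac{2\cos(2\pi\beta P_J+2k\theta)}{n}\Big)^N\Big]\\
=\prod_{j=1}^4\cN(P_j)\sum_{|k|\le u}\sum_{|l|\le v}\Phi(P_1+k\beta+l/\beta).
\end{multline}
\end{prop}

\begin{proof}
\emph{Step 1: minimal models.} Fix odd labels $(r_j,s_j)$ and put $P_j=P_{r_j,s_j}$. Consider a minimal model in which all $\Delta_j<0$ and $p$ is large compared with the labels. Since $2\pi\beta P_j\equiv r_j\theta$ modulo $2\pi$, we have $f_{P_j}=e_{r_j}/[r_j]$, where $e_r(a)=[ra]/[a]$. For $r+r'<p$, these functions satisfy
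\[
e_re_{r'}=e_{|r-r'|+1}+e_{|r-r'|+3}+\dots+e_{r+r'-1},\qquad \sum_a\varpi(a)e_r(a)e_{r'}(a)=\delta_{rr'}.
\]
Moreover $e_r$ is an eigenfunction of $w$ with eigenvalue $\omega_r=2\cos(r\theta)/n$.

Summing over heights across $\eta_j$ thus produces the factor $\sigma_j=\omega_{r_j}/[r_j]\ne0$. For three fields allowed by the fusion rules, the remaining sum is $1$. Comparing Corollary~\ref{c:sphere} with \eqref{e:three}, the numbers $\nu_{P_j}/(\sigma_j\cN(P_j))$ have product $1$ over every such triple. The triples $(P_j,P_j,P_j)$ and $(P_j,P_j,P_0)$ are allowed, because the labels are odd. Hence $\nu_{P_j}=\sigma_j\cN(P_j)$.

For four fields, the remaining sum is $\sum_r\omega_r^N$. Here $r$ runs over the indices occurring both in $e_{r_2}e_{r_J}$ and in the product of the other two functions. Take $(r_2,s_2)=(2u+1,2v+1)$. Suppose that $r_1,r_3,r_4$ satisfy the three triangle inequalities with a margin larger than $2u$, and $s_1,s_3,s_4$ with a margin larger than $2v$. Then $r$ runs over $r_J+2k$ with $|k|\le u$. The momenta in \eqref{e:mm4} are $P_1+k\beta+l/\beta$ with $|k|\le u$ and $|l|\le v$. So Corollary~\ref{c:sphere} gives \eqref{e:deg}, with the blocks of the minimal model.

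\emph{Step 2: generic parameters.} The singular vector of the second field gives a Fuchsian BPZ equation in $z$ of order $(2u+1)(2v+1)$, with singular points $0,1,\infty$ \cite{BPZ,IK}. Its coefficients are polynomial in the other weights and continuous in $\beta$. Its exponents at $0$ are $\Delta(P)-\Delta_1-\Delta_2$, where $P$ runs over the momenta in \eqref{e:deg}.

At our irrational $\kappa$, exclude the discrete set of real $P_1$ for which two exponents differ by an integer, or a denominator $C(P,P,P_0)$ in \eqref{e:deg} vanishes. Near any other value, the normalized Frobenius solutions are jointly continuous in the parameters and holomorphic in $(P_1,P_3,P_4)$. They are the blocks $\mathcal F_P$, both for $P_1\notin\R$ and in the minimal models of Step 1. We use them to define the right side of \eqref{e:deg} for real $P_1$.

Keep the labels fixed and let $4p/p'\uparrow\kappa$. By Lemmas~\ref{l:est}(2) and~\ref{l:cont}, \eqref{e:deg} holds at $\kappa$ for all non-excluded labels as in Step 1. The resulting triples $(P_1,P_3,P_4)$ are dense in $(-P_0,P_0)^3$. Indeed, $k\beta$ is equidistributed modulo $1/\beta$, so any triple can be approximated with $r_1,r_3,r_4\in[L,1.1L]$ and $L$ large, and such labels satisfy the triangle conditions. By continuity, \eqref{e:deg} holds on an open subset of $\R^3$. Analytic continuation in $(P_1,P_3,P_4)$ completes the proof.
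\end{proof}

\subsection{A uniform bound on the integrand}

To let $u,v\to\infty$ we need to control $\Phi$ along the whole contour. We include a proof of the required bound on conformal blocks. It solves Zamolodchikov's recursion by the Cauchy determinants familiar from soliton theory.

\begin{lem}\label{l:block}
Let $\eps>0$. The series $H(P^2,q)$ converges, and is bounded, uniformly for $P\in\R+\ii\eps$ and $(q,\beta,\Delta_1,\dots,\Delta_4)$ in any compact subset of $\D\times(0,\infty)\times\C^4$.
\end{lem}

\begin{proof}
\emph{Step 1: large internal weight.} We show that, as a formal series in $q$,
\begin{equation}\label{e:asym}
H(x,q)=1+h(q)/x+O(x^{-2}),
\end{equation}
where the coefficients of $h$ are polynomials of degree at most $2$ in $(c,\Delta_1,\dots,\Delta_4)$.

We use the exact expression of the block in pillow coordinates \cite[Sec.~7]{MSZ}:
\[
H(x,q)\prod_{m\ge1}(1-q^{2m})^{-1/2}=\sum_{m\ge0}q^m(\xi'_m,\xi_m).
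\]
Here $(\cdot,\cdot)$ is the Shapovalov form on the Verma module of highest weight $\Delta=x-P_0^2$. The vectors $\xi=\sum\xi_m$ and $\xi'=\sum\xi_m'$, graded by level and starting with the highest weight vector, are created by two fields at $\zeta=\pm2$ in the coordinate $y$ given by $\zeta=y+1/y$. The vector field $(y^{m+1}-y^{1-m})\partial_y$ is polynomial in $\zeta$ and vanishes at $\pm2$. Its Ward identity is therefore $(L_m-L_{-m})\xi=a_m\xi$, with $a_m$ linear in $(c,\Delta_1,\Delta_2)$. The same holds for $\xi'$ with $(c,\Delta_3,\Delta_4)$.

Put $t=(2\Delta)^{-1/2}$ and $\alpha_m=tL_m$ for $m\ne0$. Then $[\alpha_m,\alpha_k]=t(m-k)\alpha_{m+k}$ if $m+k\ne0$, and
\[
[\alpha_m,\alpha_{-m}]=m+t^2\big(2m(L_0-\Delta)+c(m^3-m)/12\big).
\]
In the basis of ordered monomials in the $\alpha_{-m}$, the Gram matrix is polynomial in $t$ and $t^2c$. At $t=0$ it is the invertible Gram matrix of the Fock space. By induction on the level, the Ward identities show that the pairings of $\xi$ with this basis are polynomial in $t$, $t^2c$ and the $ta_m$. So $(\xi_m',\xi_m)$ is holomorphic at $t=0$, and its coefficient of $t^2$ has degree at most $2$. It is even in $t$, being rational in $\Delta$. At $t=0$ both vectors are $\exp(\sum\alpha_{-m}^2/2m)$ applied to the Fock vacuum, and their graded pairing is $\prod(1-q^{2m})^{-1/2}$. This proves \eqref{e:asym}.

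\emph{Step 2: determinants.} Let $\beta^2\in\C\setminus\mathbb Q$. For $i=(r,s)$ with $r,s\ge1$, put $m_i=rs$, $x_i=P_{r,s}^2$ and $y_i=x_i+m_i$. The known residues of the block \cite{Z1,Ya}, together with \eqref{e:asym}, give the recursion
\[
H(x,q)=1+\sum_i\frac{R_iq^{m_i}}{x-x_i}H(y_i,q),\qquad R_{r,s}=-\frac12\,\frac{\prod_{k,l}\prod_\mu(\mu+2P_{k,l})}{\prod'_{k,l}2P_{k,l}}.
\]
In the numerator, $\mu$ takes the four values $2(P_2\pm P_1)$ and $2(P_3\pm P_4)$, while $k=1-r,3-r,\dots,r-1$ and $l=1-s,3-s,\dots,s-1$. In the denominator, $-r<k\le r$ and $-s<l\le s$, with $(0,0)$ and $(r,s)$ omitted.

Define matrices by $K_{ij}=R_jq^{m_j}/(y_i-x_j)$ and $K^x_{ij}=K_{ij}-R_jq^{m_j}/(x-x_j)$. The recursion at $x=y_i$ says that $(H(y_i,q))_i=(1-K)^{-1}\mathbf 1$. The rank one determinant formula then gives
\begin{equation}\label{e:det}
H=\frac{\det(1-K^x)}{\mathsf d},\qquad h=-\frac{q\,\mathsf d'(q)}{\mathsf d(q)},\qquad\text{where }\mathsf d(q)=\det(1-K).
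\end{equation}
To see the second identity, write $m_j=y_j-x_j$ and use that $K$ commutes with $(1-K)^{-1}$. This gives
\[
-q\,\mathsf d'/\mathsf d=\sum_{i,j}(1-K)^{-1}_{ji}(y_i-x_j)K_{ij}=\sum_jR_jq^{m_j}H(y_j,q)=h.
\]

\emph{Step 3: coefficients of the determinants.} Let $m$ be large and let the parameters, including $1/\beta$, be bounded. Suppose that $|x-x_i|\ge\eps^2/2$ whenever $m_i\le m$, and that
\begin{equation}\label{e:dio}
|k\beta^2-l|\ge m^{-4}\quad\text{for integers with }0<\max(|k|,|l|)\le2m.
\end{equation}
We claim that the coefficients of both determinants up to order $m$ are at most $\exp(Cm^{4/5})$.

Match the four numerator factors of $R_{r,s}$ at $(k,l)$ with the denominator factors at $(k,l)+\{0,1\}^2$. Each ratio is at most $1+C/|P_{k',l'}|$, where $(k',l')$ is the denominator index, and the two unmatched factors are $O(m)$. The momenta in a row or column are equally spaced. So by \eqref{e:dio}, the product over a row or column is at most $m^C$. Hence $|R_{r,s}|\le m^{C\min(r,s)}$ for $rs\le m$. Also, for $i=(r,s)$ and $j=(r',s')$,
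\[
|y_i-x_j|=|P_{r-r',-s-s'}P_{r+r',s'-s}|\ge m^{-C}.
\]

Expand each determinant in principal minors. Only index sets $S$ with $\sum_{i\in S}m_i\le m$ contribute. Splitting according to whether $m_i\le\sqrt m$ shows that $|S|\le C\sqrt m\log m$. By the Cauchy--Schwarz inequality, $\sum_{S}\min(r,s)\le\sqrt{m|S|}$. There are at most $m^{2|S|}$ sets of each size, and each minor has $|S|!$ terms. The claim follows.

\emph{Step 4: the denominator has no zeros.} If $\beta^2$ is a positive quadratic irrational, then \eqref{e:dio} holds for all large $m$, so $\mathsf d$ is holomorphic in $\D$. By Step 1, $h$ is a polynomial in $(c,\Delta_j)$ whose coefficients are finitely many fixed series in $q$. Each of these is a linear combination of values of $h$ at such parameters. By \eqref{e:det}, each is meromorphic in $\D$ with at most simple poles.

Fix such a $\beta$ and a point of $\D$. The residue of $h/q$ there is an integer, and is polynomial in the $\Delta_j$. It is therefore constant. If the four values of $\mu$ are $0$, $2P_{1,0}$, $2P_{0,1}$ and $2P_{1,1}$, then every $R_i$ vanishes, so this constant is $0$. Thus the fixed series are holomorphic in $\D$. It follows that $1/\mathsf d=\exp\int_0^qh\,\dd q/q$ is holomorphic in $\D$, with bounds that are locally uniform in all the parameters.

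\emph{Step 5: all values of $\beta$.} Let $\beta_0>0$ and $x=P^2$. Then $x$ has distance at least $\eps^2$ from $[0,\infty)$. Fractions with denominator at most $2m$ are at least $1/(4m^2)$ apart. So for large $m$, \eqref{e:dio} holds on one of the two circles $|\beta^2-\beta_0^2|=m^{-4}$ or $3m^{-4}$. Inside this circle, the poles $x_i$ with $m_i\le m$ move by $O(m^{-2})$, so $H_m(x)$ is holomorphic in $\beta^2$ there. Steps 3 and 4 give $|H_m(x)|\le C_\delta e^{\delta m}$ on the circle, for every $\delta>0$. The maximum principle gives the same bound at $\beta_0$, with the stated uniformity.
\end{proof}

\begin{cor}\label{c:gauss}
On $\R+\ii\eps$ we have $|\Phi(P)|\le Ce^{-\delta|P|^2}$, with $C,\delta>0$ locally uniform in $\beta$ and the $P_j$. In particular, $\mathcal Z$ is independent of $\eps$, continuous in $\beta$, and entire in the $\Delta_j$.
\end{cor}

\begin{proof}
Iterate the relation
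\[
\Upsilon(x+\beta)=\pi^{-1}\beta^{1-2\beta x}\,\Gamma(\beta x)^2\sin(\pi\beta x)\,\Upsilon(x)
\]
and use Stirling's formula. For real $x\to\pm\infty$ and bounded real $y$, this gives
\[
\log|\Upsilon(Q/2+x+\ii y)|\le x^2\log|x|-\tfrac32x^2+O(|x|\log|x|),
\]
with equality if $y$ stays away from $0$. The coefficient in \eqref{e:Z} has eight such factors with $x=\Re P+O(1)$ in its numerator. It has two with $x=2\Re P+O(1)$ and $y=2\eps$ in its denominator. So its modulus is at most $16^{-2(\Re P)^2}e^{O(|P|\log|P|)}$. By \eqref{e:H} and Lemma~\ref{l:block}, $|\Phi(P)|\le|q|^{2(\Re P)^2}e^{O(|P|\log|P|)}$.
\end{proof}

\subsection{The four-point function}\label{s:liou}

\begin{proof}[Proof of Theorem~\ref{t:L}]
First let $\kappa$ be irrational. Take $P_2,P_3,P_4\in(-P_0,P_0)$, and $P_1\in\R+\ii\eps$ with $\Re\Delta_1<0$. Choose $u,v\to\infty$ such that
\[
P_{2u+1,2v+1}=P_0+u\beta-v/\beta\longrightarrow P_2,
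\]
and divide \eqref{e:deg} by $2u+1$.

On the left, expand the power of the cosine. Since $\theta/\pi$ is irrational,
\[
\frac1{2u+1}\sum_{|k|\le u}\big(2\cos(2\pi\beta P_J+2k\theta)\big)^N\longrightarrow\binom N{N/2}.
\]
These averages are bounded by $C^N$. By Lemma~\ref{l:est}(2), the left side converges to the expectation in the theorem.

On the right, $v/\beta=u\beta+O(1)$. For $|k|\le u-\sqrt u$, the terms missing from the sum over all $l\in\mathbb Z$ therefore have $|k\beta+l/\beta|\ge\beta\sqrt u-O(1)$. By Corollary~\ref{c:gauss}, the sum over $|l|\le v$ equals $\Psi(k\beta)+o(1)$, uniformly in these $k$, where
\[
\Psi(x)=\sum_{l\in\mathbb Z}\Phi(P_1+x+l/\beta)
\]
is formed with the limiting value of $P_2$. The other $O(\sqrt u)$ values of $k$ contribute $O(1)$ each. The function $\Psi$ is continuous with period $1/\beta$, and its mean is $\beta\mathcal Z(z)$. Since $k\beta$ is equidistributed modulo $1/\beta$, the right side converges to $\beta\prod_j\cN(P_j)\,\mathcal Z(z)$.

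Both sides of the resulting identity are holomorphic where all $\Re\Delta_j<0$, so it holds in that region. Letting irrational parameters increase to any $\kappa\in(8/3,4]$ extends it to this $\kappa$, by Lemmas~\ref{l:est}(2) and~\ref{l:cont} and Corollary~\ref{c:gauss}.

Finally, set all $\Delta_j$ equal to a real number $t$. The expectation is then the Laplace transform of a positive measure, and the right side is analytic for $t<\Delta_*$. By Landau's theorem, the expectation is finite for all $t<\Delta_*$. The radii are bounded above, so it is holomorphic where all $\Re\Delta_j<\Delta_*$, and the identity holds there.
\end{proof}

\end{document}
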